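\documentclass[10pt]{article}
\usepackage[a4paper, total={6.6in, 9.2in}]{geometry}
\usepackage{amsthm,amsmath,amssymb,esint,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\Hess}{\mathsf{Hess}\,}
\newcommand{\Div}{\mathsf{div}}
\newcommand{\Lip}{\mathsf{Lip}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\diam}{\mathsf{diam}}
\newcommand{\BV}{\mathsf{BV}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
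\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\mres}{\,\llcorner\,}
\numberwithin{equation}{section}

\title{Minimal Hypersurfaces and Yau's Conjecture\\ for Generic Weights on $\RCD$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a generic version of Yau's conjecture on compact $\RCD(K,N)$ spaces of dimension at least two whose singular set has codimension two. For a residual set of weights, there are infinitely many independent minimal hypersurfaces for the weighted area. A non-collapsed space without boundary contains at least $N$ of them for every weight, including the constant one. The main step is an extension of the Hutchinson--Tonegawa theorem to $\RCD(K,N)$ spaces: the energy of solutions of the Allen--Cahn equation concentrates, with integer multiplicity, on a closed rectifiable set of zero mean curvature. The proof uses no monotonicity formula.
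\end{abstract}

\noindent{\small\textbf{Keywords}: Minimal hypersurfaces, Allen--Cahn equation, min-max, Ricci curvature.\\
\textbf{Msc2020}: 53A10, 53C23, 49Q20, 58E05.}

\tableofcontents

\section{Introduction}

In \cite{Yau} Yau conjectured that every closed three-manifold contains infinitely many immersed minimal surfaces. On closed manifolds of dimension $3\le n\le7$, Marques and Neves \cite{MN} found at least $n$ minimal hypersurfaces, and infinitely many when the Ricci curvature is positive. Irie, Marques and Neves \cite{IMN} showed that minimal hypersurfaces are dense for a generic metric, and Song \cite{Song} proved the conjecture for all metrics. Li \cite{Li} obtained infinitely many for generic metrics in higher dimensions. A parallel theory, based on the Allen--Cahn equation and on the convergence theorem of Hutchinson and Tonegawa \cite{HT}, was developed by Guaraco and Gaspar \cite{Gua,GG1,GG2}; see \cite{Sheet} for recent progress.

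On $\RCD(K,N)$ spaces, the metric measure spaces with Ricci curvature at least $K$ and dimension at most $N$, the study of minimal hypersurfaces has centred on minimizers. Mondino and Semola \cite{MS} proved Laplacian comparison and partial regularity for locally perimeter minimizing sets. Cucinotta \cite{Cuc} showed that solutions of the minimal surface equation have minimizing epigraphs, and deduced the Bernstein property when $K=0$. On a compact space, however, the only global minimizers of the perimeter are the empty set and the whole space, and one has to look for unstable critical points. In this paper we construct many of them.

Let $(\X,\sd,\m)$ be a compact $\RCD(K,N)$ space of essential dimension $n$, with regular set $\cR$. We denote by $\cH$ the normalized codimension one Hausdorff measure (see Section \ref{SSbv}). We say that $\X$ has \emph{singular set of codimension two} if $\X\setminus\cR$ is negligible for the codimension $\alpha$ Hausdorff measure for every $\alpha\in(1,2)$. This holds for all non-collapsed spaces without boundary \cite{DG}, hence for non-collapsed limits of closed manifolds with a lower Ricci bound and for Alexandrov spaces without boundary. The singular set may be dense.

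Let $\cD$ be the Banach space of bounded functions with bounded Laplacian, with norm $\|g\|_\infty+\|\Delta g\|_\infty$. Its elements are Lipschitz. A \emph{weight} is a positive function $a\in\cD$, and $\cA\subset\cD$ denotes the open set of weights. We are interested in critical points of $S\mapsto\int_Sa\,d\cH$. On a manifold this is the area in a conformal metric, and $a\equiv1$ gives the usual area. We approximate it by
\begin{equation}\label{energy}
E_{\ep,a}(u):=\int_\X e\,d\m,\qquad e:=\frac38\Big(\ep|\nabla u|^2+\frac{a^2(1-u^2)^2}{\ep}\Big).
\end{equation}
A \emph{solution for} $(\ep,a)$ is a function $u\in\W^{1,2}(\X)$ such that $|u|\le1$ and
\begin{equation}\label{AC}
\ep^2\Delta u=-2a^2u(1-u^2).
\end{equation}

\begin{definition*}
A non-zero finite measure $\mu$ is a \emph{limit interface} for $a\in\cA$, written $\mu\in\cL(a)$, if there are $\ep_k\to0$, weights $a_k\to a$ in $\cD$ and solutions for $(\ep_k,a_k)$ whose energy measures $e_k\m$ converge weakly to $\mu$. We call $\mu$ an \emph{$a$-minimal hypersurface}, written $\mu\in\cM(a)$, if it is a limit interface for some weight which equals $a$ near $\supp(\mu)$. Its \emph{area} is $\mu(\X)$.
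\end{definition*}

Theorem \ref{T3} below justifies the name: these measures are closed rectifiable sets of zero weighted mean curvature, counted with integer multiplicity. Multiples and unions of given hypersurfaces should not count as new ones, so we count \emph{linearly independent} measures. Our main result is the following.

\begin{mainthm}\label{T1}
Let $(\X,\sd,\m)$ be a compact $\RCD(K,N)$ space with $n\ge2$ and singular set of codimension two. For every $a$ in a residual subset of $\cA$ there are infinitely many linearly independent $a$-minimal hypersurfaces. More precisely, either the union of the supports of the $a$-minimal hypersurfaces is dense in $\X$, or the set of their areas contains an open interval.
\end{mainthm}

The second result needs no genericity, so it applies to the unweighted area.

\begin{mainthm}\label{T2}
Let $(\X,\sd,\m)$ be as in Theorem \ref{T1} and let $a$ be any weight.
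\begin{enumerate}
\item There are at least two linearly independent $a$-minimal hypersurfaces. If $\X$ is non-collapsed, there are at least $N$.
\item For every non-empty open set $U$ there are weights $a'$, arbitrarily close to $a$ and equal to $a$ outside $U$, such that some $a'$-minimal hypersurface meets $U$.
\end{enumerate}
\end{mainthm}

The classical statement of this kind on singular spaces is Pogorelov's theorem on three closed quasigeodesics on a convex surface \cite{Pog}. For $n\ge3$, as far as we know, Theorems \ref{T1} and \ref{T2} are new even for Ricci limits and for boundaries of convex bodies. They rest on the next theorem, which extends the one of Hutchinson and Tonegawa to every compact $\RCD(K,N)$ space, collapsed or not. We write $\sd^a_S(x)$ for the infimum of $\int_\gamma a$ over the curves $\gamma$ joining $x$ to $S$.

\begin{mainthm}\label{T3}
Let $(\X,\sd,\m)$ be a compact $\RCD(K,N)$ space, let $\mu\in\cL(a)$ and set $S:=\supp(\mu)$. There is $C>0$ such that the following hold.
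\begin{enumerate}
\item $\m(S)=0$ and $\cH\mres S\le C\mu$.
\item $\Delta\sd^a_S\le C\,\sd^a_S$ on $\X\setminus S$, in the sense of distributions.
\item $S\cap\cR$ is $(n-1)$-rectifiable and $\mu\mres\cR=\theta\,a\,\cH\mres(S\cap\cR)$, where $\theta$ takes positive integer values.
\item If $\X$ has singular set of codimension two, then $\mu(\X\setminus\cR)=\cH(S\setminus\cR)=0$.
\end{enumerate}
\end{mainthm}

Item 2 is the vanishing of the mean curvature. On the two sides of a smooth hypersurface, $\Delta\sd_S^a$ tends to $\pm(aH+\partial_\nu a)$, so that item 2 forces $aH+\partial_\nu a=0$. For $a\equiv1$ it gives the Laplacian comparison proved for minimizers in \cite{MS}, and wherever $\X$ is smooth $\mu$ is a stationary integral varifold (Remarks \ref{Rlap} and \ref{Rsmooth}). Item 4 needs some assumption, since in a Euclidean ball the energy can concentrate on the boundary \cite{MNW}.

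Let us describe the proof of Theorem \ref{T3}. The argument of \cite{HT} depends throughout on a monotonicity formula, obtained by testing the stress-energy identity with a radial vector field. On an $\RCD$ space the derivatives of the available vector fields are only in $\sL^2$. They have no trace on a hypersurface, so the identity cannot even be passed to the limit. We test it instead with the gradient of the Newtonian potential of the energy density itself. The integrated Bochner inequality then cancels the divergent terms and leaves the following estimate.

\begin{mainthm}\label{T4}
Let $(\X,\sd,\m)$ be a compact $\RCD(K,N)$ space with $N>1$, let $\ep\le1$, and let $u$ be a solution for $(\ep,a)$ with $E_{\ep,a}(u)\le\Lambda$. Set $Q:=\frac34\ep\,du\otimes du$ and let $f$ solve $\Delta f=e-\fint_\X e\,d\m$. Then
\[
\int_\X|\Hess f-Q|^2\,d\m+\int_\X\big|e^2-|Q|^2\big|\,d\m+\|\nabla f\|_{\sL^{2N/(N-1)}}\le C,
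\]
where $C$ depends only on $\X$, $\Lambda$, $\|a\|_\cD$ and $\min a$.
\end{mainthm}

For comparison, $\int e^2\,d\m$ is of order $1/\ep$. The computation is a diffuse analogue of the argument of Choi and Wang \cite{CW}, who applied Reilly's formula to a function harmonic off a minimal hypersurface.

Theorem \ref{T4} says that $\nabla f$ is bounded in $\W^{1,2}$, except that it increases by $a\nu$ across each transition layer with normal $\nu$. In the limit $\nabla f$ has bounded variation and $\mu$ is its jump part, so rectifiability follows from the structure theory of \cite{BPS1,BPS2,BG}. If $\nabla g$ is close to $\nu/a$, then $\nabla f\cdot\nabla g$ increases by about $1$ across each layer. Hence $\exp(2\pi i\,\nabla f\cdot\nabla g)$ has almost no jump in the limit, and this gives integrality.

For Theorems \ref{T1} and \ref{T2} we use min-max values of $E_{\ep,a}$ like those of \cite{GG1}. The counting argument is adapted from \cite{MN} and the Baire argument from \cite{IMN,Li}. In place of the Weyl law used in the last two papers, we rely on an elementary inequality between consecutive min-max values (Lemma \ref{Lgap}).

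Two questions are not settled here. We prove no regularity beyond rectifiability; in particular our hypersurfaces may have self-intersections. We also do not obtain infinitely many hypersurfaces for \emph{every} weight, since the arguments of \cite{MN,Song} use embeddedness.

Section \ref{S2} collects the known results that we use. Theorem \ref{T4} is proved in Section \ref{S3}, Theorem \ref{T3} in Section \ref{S4}, and Theorems \ref{T1} and \ref{T2} in Section \ref{S5}.

\section{Preliminaries}\label{S2}

From now on $(\X,\sd,\m)$ is a compact $\RCD(K,N)$ space which is not a point, with $1<N<\infty$ and $\supp(\m)=\X$. We set $\kappa:=\max\{-K,0\}$. Integrals are over $\X$ and with respect to $\m$ unless we say otherwise. We write $h_k\wto\lambda$ when the measures $h_k\m$ converge weakly to $\lambda$.

\subsection{Calculus on RCD(K,N) spaces}

The space $\X$ is geodesic and doubling, and it supports a $(1,1)$-Poincar\'e inequality on balls. Consequently $\|\chi\|_{N/(N-1)}\le C\int(|\chi|+|\nabla\chi|)$, and $\BV(\X)$ embeds compactly in $\sL^1(\X)$. The strong maximum principle holds: a continuous Sobolev function $\chi\ge0$ with $\Delta\chi\le C\chi$ in a connected open set is either positive or identically zero there. (Apply the principle for superharmonic functions \cite{BB} to $\chi(x)\cos(\sqrt C\,t)$ in $\X\times\R$.) The Bishop--Gromov inequality gives
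\begin{equation}\label{annuli}
\m\big(\{|\sd(\cdot,x)-t|<\ep\}\big)\le C\ep\,\m(B_t(x))/t\qquad\text{for }0<2\ep<t\le\diam(\X).
\end{equation}

The heat flow satisfies $\Lip(P_tg)\le Ct^{-1/2}\|g\|_\infty$ for $t\le1$, see \cite{AGS}. Writing $g=P_{r^2}g-\int_0^{r^2}P_t\Delta g\,dt$, we obtain
\begin{equation}\label{lip}
\Lip(g)\le C\big(r^{-1}\|g\|_\infty+r\|\Delta g\|_\infty\big)\qquad\text{for }g\in\cD,\ r\in(0,1].
\end{equation}
Hence $\cD$ is an algebra, it is stable under smooth compositions, and its bounded subsets are precompact in $\W^{1,2}(\X)$. It contains cut-off functions \cite{MoN}. By ultracontractivity and the spectral gap, for $h\in\sL^\infty$ of zero mean there is a unique $f\in\cD$ of zero mean with $\Delta f=h$, and $\|f\|_\infty\le C\|h\|_\infty$. By duality, $\|f\|_1\le C\|h\|_1$.

We use the second order calculus of \cite{Sav,Gig}.

\begin{proposition}\label{Pcalc}
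Every $g\in\cD$ has a Hessian in $\sL^2$, and
\begin{equation}\label{intboch}
\int|\Hess g|^2\le\int(\Delta g)^2+\kappa\int|\nabla g|^2 .
\end{equation}
If $g,h\in\cD$, then $\nabla g\cdot\nabla h\in\W^{1,2}(\X)$, with gradient $\Hess g(\nabla h)+\Hess h(\nabla g)$. If moreover $\Delta g\in\W^{1,2}(\X)$, then for every bounded $\chi\ge0$ in $\W^{1,2}(\X)$
\begin{equation}\label{boch}
-\frac12\int\nabla\chi\cdot\nabla|\nabla g|^2\ge\int\chi\big(|\Hess g|^2+\nabla g\cdot\nabla\Delta g-\kappa|\nabla g|^2\big).
\end{equation}
\end{proposition}

\subsection{Regular points and functions of bounded variation}\label{SSbv}

The regular set $\cR$ consists of the points whose only tangent space is $\R^n$ with a multiple of the Lebesgue measure. It has full measure, and the tangent module has dimension $n$ \cite{MoN,BS,GP}. A \emph{frame} is an $n$-tuple $(g_1,\dots,g_n)\in\cD^n$. We denote by $G_{ij}:=\nabla g_i\cdot\nabla g_j$ its Gram matrix, which may be singular, and by $G^*$ the adjugate of $G$. By linear algebra, for all vector fields $Y,Y'$,
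\begin{equation}\label{adj}
\det G\;Y\cdot Y'=\sum_{i,j}G^*_{ij}\,(Y\cdot\nabla g_i)(Y'\cdot\nabla g_j)\qquad\m\text{-a.e.}
\end{equation}
Multiplying the harmonic splitting maps of \cite{BPS1} by a cut-off function gives the next statement.

\begin{proposition}\label{Psplit}
Let $x\in\cR$ and $\delta>0$. For all sufficiently small $r$ there is a frame such that $\fint_{B_r(x)}(|G-I|+r^2|\nabla G|^2)\le\delta$.
\end{proposition}

For $\alpha\ge1$, the codimension $\alpha$ Hausdorff measure $\cH^{-\alpha}$ is given by Carath\'eodory's construction on balls with gauge $\m(B_r(x))/r^\alpha$. We set $\cH:=\frac{\omega_{n-1}}{\omega_n}\cH^{-1}$, where $\omega_k$ is the volume of the unit ball of $\R^k$. A set is \emph{$(n-1)$-rectifiable} if, up to an $\cH$-negligible set, it is a countable union of bi-Lipschitz images of subsets of $\R^{n-1}$. The space is \emph{non-collapsed} if $\m$ is the $N$-dimensional Hausdorff measure. In that case $n=N$, and $\m(B_r(x))$ is comparable to $r^N$ for $r\le\diam(\X)$.

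Functions in $\W^{1,2}(\X)$ are always identified with their quasi-continuous representatives. Outside a set of zero $2$-capacity, the representative is the limit of the averages on small balls \cite{KL}.

For $v\in\BV(\X)$ let $v^\wedge\le v^\vee$ be the approximate limits and let $J_v:=\{v^\wedge<v^\vee\}$. The following facts come from \cite{AMP,BPS1,BPS2,BG}.

\begin{thm}\label{Tbv}
Let $v,v'\in\BV(\X)$.
\begin{enumerate}
\item The set $J_v$ is $(n-1)$-rectifiable. If $S$ is a Borel set with $\cH(S)<\infty$, then $|Dv|\mres S=(v^\vee-v^\wedge)\,\cH\mres(S\cap J_v)$. If $\Phi$ is $C^1$ and Lipschitz, then $|D\Phi(v)|\mres S=|\Phi(v^\vee)-\Phi(v^\wedge)|\,\cH\mres(S\cap J_v)$.
\item The measure $|Dv|$ vanishes on sets of zero capacity. In the $\sL^2(|Dv|)$-module generated by the traces of gradients of functions in $\cD$ there is a unique unit vector field $\nu_v$ such that, setting $Dv:=\nu_v|Dv|$,
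\[
\int v\,\Div(\chi\nabla h)=-\int\chi\,\nabla h\cdot dDv\qquad\text{for all }\chi\in\Lip(\X),\ h\in\cD .
\]
\item $\nu_v=\pm\nu_{v'}$ at $\cH$-a.e.\ point of $J_v\cap J_{v'}$.
\end{enumerate}
\end{thm}

When $Y,Y'$ are gradients of functions in $\cD$, both sides of \eqref{adj} are Sobolev functions, so they agree outside a set of zero capacity. By bilinearity and density, \eqref{adj} therefore holds $|Dv|$-a.e.\ for $Y=Y'=\nu_v$.

\section{A priori estimates for the Allen--Cahn equation}\label{S3}

In this section $u$ is a solution for $(\ep,a)$ with $\ep\le1$ and $E_{\ep,a}(u)\le\Lambda$. Constants depend only on $\X$, $\Lambda$, $\|a\|_\cD$ and $\min a$. We leave aside the solutions $u\equiv\pm1$, for which Theorem \ref{T4} is trivial. Then $u\in\cD$, and $|u|<1$ by the strong maximum principle. Integrating \eqref{AC} shows that $u$ vanishes somewhere. As is customary (see \cite{Ilm}), we invert the one-dimensional profile and set
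\[
y:=1-u^2,\qquad z:=\ep\operatorname{artanh}u,\qquad\phi:=-\frac\ep2\log y,\qquad q:=|\nabla z|^2,\qquad b:=q-a^2 .
\]
The functions $y,z,\phi$ belong to $\cD$, and $b\in\W^{1,2}(\X)\cap\sL^\infty$. The chain rule and \eqref{AC} give
\begin{equation}\label{ids}
\nabla u=\frac y\ep\nabla z,\qquad\Delta z=\frac2\ep\,ub,\qquad\nabla\phi=u\nabla z,\qquad\Delta\phi=\frac1\ep\big(yq+2u^2b\big),
\end{equation}
\begin{equation}\label{ids2}
e=\frac{3y^2}{8\ep}(q+a^2),\qquad Q=\frac{3y^2}{4\ep}\,dz\otimes dz,\qquad|Q|-e=\frac{3y^2}{8\ep}\,b .
\end{equation}
In particular $|Q|\le2e$ and $y^2/\ep\le Ce$.

\subsection{A Modica inequality}

\begin{lemma}\label{Ly}
For every Lipschitz $\chi\ge0$ we have $\ep^{-1}\int\chi y\le C\int\chi e+C\sqrt\ep\,\Lip(\chi)$. In particular $\int y\le C\ep$.
\end{lemma}
\begin{proof}
Testing \eqref{AC} with $\chi u$ gives $2\ep^{-1}\int\chi a^2u^2y=\ep\int\chi|\nabla u|^2+\ep\int u\nabla u\cdot\nabla\chi$. The last term is at most $C\sqrt\ep\,\Lip(\chi)$, and $y=u^2y+y^2$.
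\end{proof}

The next proposition is a version of Modica's inequality \cite{Mod}, which in Euclidean space with $a\equiv1$ reads $b\le0$.

\begin{proposition}\label{Pmod}
There is $C_0>0$ such that $b\le C_0\,\ep\,(2\ep+\phi)$. Moreover $0\le\phi\le C$, $q\le C$ and $b\le C\ep$.
\end{proposition}
\begin{proof}
Choose $C_0>0$ with $C_0\ge\kappa$ and $2C_0a^2\ge\Delta(a^2)$. Let $\chi\ge0$ be bounded and in $\W^{1,2}(\X)$. By \eqref{ids},
\[
\nabla z\cdot\nabla\Delta z=\frac2{\ep^2}\,yqb+\frac2\ep\nabla\phi\cdot\nabla b,\qquad\nabla(y^2)=-\frac4\ep\,y^2\nabla\phi .
\]
We apply \eqref{boch} to $z$ with test function $y^2\chi$. The terms containing $\nabla\phi\cdot\nabla b$ cancel, and we get
\begin{equation}\label{bz}
-\frac12\int y^2\,\nabla\chi\cdot\nabla b\ge\int\chi y^2\Big(|\Hess z|^2+\frac2{\ep^2}\,yqb-C_0(q+a^2)\Big).
\end{equation}
Again by \eqref{ids}, $\ep\,\Div(y^2\nabla\phi)=y^2\big(yq-2u^2(q+a^2)\big)$. Hence $\beta:=b-C_0\ep(2\ep+\phi)$ satisfies
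\[
-\frac12\int y^2\,\nabla\chi\cdot\nabla\beta\ge\int\chi y^3\Big(\frac2{\ep^2}\,qb-C_0(q+a^2)-\frac{C_0}2q\Big).
\]
On $\{\beta>0\}$ we have $b>2C_0\ep^2$ and $q>a^2$, so the last bracket is positive there. With $\chi:=\beta_+$ the left-hand side is non-positive. Thus $\beta\le0$.

It follows that $|\nabla\phi|^2\le q\le C(1+\ep\phi)$, so $\sqrt{1+\ep\phi}$ is $C\ep$-Lipschitz. This function equals $1$ at a zero of $u$. Hence $\phi\le C$, and the remaining bounds follow.
\end{proof}

\subsection{The potential of the energy density}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $\bar e:=\fint e$, normalize $f\in\cD$ to have zero mean, and set $B:=\Hess f-Q$ and $F:=\sqrt{1+|\nabla f|^2}$.

\emph{Step 1: the stress-energy identity.} By \eqref{AC} and Proposition \ref{Pcalc},
\[
\nabla e=\frac{3\ep}4\big(\Hess u(\nabla u)+\Delta u\,\nabla u\big)+\frac{3y^2}{8\ep}\nabla(a^2),
\]
\[
\int\Delta u\;\nabla u\cdot\nabla f=-\int\big(\Hess u(\nabla u,\nabla f)+\Hess f(\nabla u,\nabla u)\big).
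\]
Therefore
\begin{equation}\label{stress}
\int Q\cdot\Hess f=\int e\,\Delta f+\int\frac{3y^2}{8\ep}\nabla(a^2)\cdot\nabla f\ge\int e\,\Delta f-C\int eF .
\end{equation}

\emph{Step 2: the cancellation.} We expand $|B|^2$ and use \eqref{intboch}, \eqref{stress} and the identity $(\Delta f)^2-2e\Delta f=\bar e^2-e^2$. This gives
\[
\int|B|^2+\int\big(e^2-|Q|^2\big)\le\bar e^2\m(\X)+\kappa\int|\nabla f|^2+C\int eF .
\]
By \eqref{ids2} and Proposition \ref{Pmod} we have $|Q|-e\le C$, so $(|Q|^2-e^2)_+\le Ce$. Since $F\ge1$, we conclude that
\begin{equation}\label{step2}
\int|B|^2+\int\big|e^2-|Q|^2\big|\le C\|F\|_2^2+C\int eF .
\end{equation}

\emph{Step 3: a reverse H\"older inequality.} Since $Q$ is non-negative,
\[
\int(e-\bar e)F=-\int\nabla f\cdot\nabla F=-\int\frac{\Hess f(\nabla f,\nabla f)}F\le\int|B|F .
\]
Thus $\int eF\le(\|B\|_2+C)\|F\|_2$. Inserting this in \eqref{step2} and using Young's inequality, we obtain
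\begin{equation}\label{step3}
\int|B|^2+\int\big|e^2-|Q|^2\big|+\int eF\le C\|F\|_2^2 .
\end{equation}
As $|\nabla(F^2)|\le2F(|B|+2e)$, the Sobolev inequality applied to $F^2$ yields
\begin{equation}\label{rh}
\|F\|_{2N/(N-1)}\le C\|F\|_2 .
\end{equation}

\emph{Step 4: the bound on $\|F\|_2$.} We have $\|\Delta f\|_1\le2\Lambda$, hence $\|f\|_1\le C$ and $\m(\{|f|\ge t\})\le C/t$. Testing the equation for $f$ with the truncation of $f$ at height $t$ gives $\int_{\{|f|<t\}}|\nabla f|^2\le2\Lambda t$. By H\"older's inequality and \eqref{rh},
\[
\|F\|_2^2\le\m(\X)+2\Lambda t+Ct^{-1/N}\|F\|_2^2 .
\]
Taking $t$ large we get $\|F\|_2\le C$. The theorem now follows from \eqref{step3} and \eqref{rh}.
\end{proof}

We deduce equipartition of the energy, and the fact that the layers are flat at scale $\ep$.

\begin{corollary}\label{Cequi}
We have $\ \ep^{-1}\int y^2|b|+\ep\int y^2|\Hess z|^2\le C\ep^{1/3}$.
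\end{corollary}
\begin{proof}
By \eqref{ids2} and Theorem \ref{T4}, $\int y^4|b|\le C\ep^2$. For every $\delta>0$ we have $y^2\le\delta y+\delta^{-2}y^4$. Since $|b|\le C$, Lemma \ref{Ly} gives $\ep^{-1}\int y^2|b|\le C\delta+C\ep\delta^{-2}$, and we choose $\delta=\ep^{1/3}$. The bound on the Hessian then follows from \eqref{bz} with $\chi\equiv1$.
\end{proof}

\section{Structure of limit interfaces}\label{S4}

In this section we prove Theorem \ref{T3}. Let $u_k$ be solutions for $(\ep_k,a_k)$ with $\ep_k\to0$, $a_k\to a$ in $\cD$ and $e_k\wto\mu\ne0$. The results of Section \ref{S3} hold for large $k$ with uniform constants. We keep its notation and often omit the index $k$. After passing to a subsequence, $\phi_k$ converges uniformly to a Lipschitz function $\varrho\ge0$, and the potentials $f_k$ converge weakly in $\W^{1,2}(\X)$ to a function $f_\infty$. By \eqref{ids2} and Corollary \ref{Cequi},
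\begin{equation}\label{Qmu}
|Q_k|\wto\mu .
\end{equation}

\subsection{The support has zero mean curvature}

\begin{proposition}\label{Psupp}
The set $S:=\{\varrho=0\}$ is the support of $\mu$, and $\varrho=\sd^a_S$. Items 1 and 2 of Theorem \ref{T3} hold.
\end{proposition}
\begin{proof}
Since $y=\exp(-2\phi/\ep)$ and $e\le Cy^2/\ep$, the measure $\mu$ is concentrated on $S$. By \eqref{ids} and Proposition \ref{Pmod},
\begin{equation}\label{lapphi}
\Delta\phi\le Cy/\ep+2C_0(2\ep+\phi).
\end{equation}
Lemma \ref{Ly} lets us pass to the limit, and we obtain in the sense of distributions
\begin{equation}\label{laprho}
\Delta\varrho\le C\mu+2C_0\,\varrho\,\m\qquad\text{on }\X .
\end{equation}

\emph{The gradient of $\varrho$.} By \eqref{lapphi} and $\int\Delta\phi=0$, the functions $\Delta\phi_k$ are bounded in $\sL^1$. Hence $\int|\nabla(\phi_k-\phi_l)|^2\le C\|\phi_k-\phi_l\|_\infty$, and $\phi_k\to\varrho$ strongly in $\W^{1,2}(\X)$. The identity $\int\Delta\phi=0$ also gives $2\int u^2b=-\int yq\to0$. As $b\le C\ep$, we get $u^2b\to0$ in $\sL^1$. Thus $|\nabla\phi_k|^2-a_k^2=u^2b-a_k^2y\to0$ in $\sL^1$, so that $|\nabla\varrho|=a$ almost everywhere. In particular $\m(S)=0$ and, $a$ being continuous, $\varrho\le\sd^a_S$.

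\emph{The inequality $\varrho\ge\sd^a_S$.} We use Agmon's exponential weights. Fix $\tau\in(0,1)$ and $\delta>0$, and set $\psi:=(\sd^a_S-\delta)_+$ and $\Psi:=\exp(2\tau\psi/\ep)$. We have $\ep^2\Delta y=y(4a_k^2u^2-2yq)\ge y(4a_k^2-Cy)$, while
\[
\ep^2\int\Psi^2y\,\Delta y=-\ep^2\int|\nabla(\Psi y)|^2+\ep^2\int y^2|\nabla\Psi|^2\le4\tau^2\int a^2\Psi^2y^2 .
\]
Therefore $\int\Psi^2y^2(4a_k^2-4\tau^2a^2-Cy)\le0$. On $\{\psi>0\}$ the function $y$ tends to zero uniformly, and on $\{\psi=0\}$ we have $\Psi=1$. Hence $\int\Psi^2y^2=\int\exp(4(\tau\psi-\phi_k)/\ep_k)$ stays bounded, which forces $\tau\psi\le\varrho$. Letting $\tau\to1$ and $\delta\to0$ gives $\varrho=\sd_S^a$.

\emph{The support.} If some $x\in S$ were outside $\supp(\mu)$, then \eqref{laprho} and the strong maximum principle would give $\varrho\equiv0$ near $x$. This contradicts $\m(S)=0$. Thus $S=\supp(\mu)$, and item 2 follows from \eqref{laprho}.

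\emph{The measure of $S$.} Let $\chi\ge0$ be Lipschitz. Testing \eqref{laprho} with $\chi(1-\varrho/r)_+$, and using $\m(S)=0$, we find
\[
\limsup_{r\to0}\frac1r\int_{\{\varrho<r\}}\chi\,a^2\le C\int\chi\,d\mu .
\]
Let $S'\subset S$ be compact, let $\chi=1$ near $S'$, and let $\{x_i\}$ be a maximal $r$-separated subset of $S'$. The balls $B_r(x_i)$ cover $S'$, and the balls $B_{r/2}(x_i)$ are disjoint and contained in $\{\varrho<Cr\}$. By doubling, $\limsup_{r\to0}\sum_i\m(B_r(x_i))/r\le C\int\chi\,d\mu$. Taking the infimum over $\chi$ gives $\cH(S')\le C\mu(S')$, which proves item 1.
\end{proof}

\begin{remark}\label{Rlap}
Suppose that $a\equiv1$ near $S$. By \cite{CM}, on $\X\setminus S$ the singular part of $\Delta\sd_S$ is non-positive and its regular part is $(\log h)'$, where $h$ is a $\mathsf{CD}(K,N)$ density on each ray leaving $S$. Item 2 gives $(\log h)'(0^+)\le0$ on almost every ray. One-dimensional comparison then yields $\Delta\sd_S\le t_{K,N}(\sd_S)$ on all of $\X\setminus S$, where $t_{K,N}'=-K-t_{K,N}^2/(N-1)$ and $t_{K,N}(0)=0$. This is the bound proved for perimeter minimizers in \cite{MS}.
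\end{remark}

\subsection{Traces and frames}

From now on $\alpha:=2N/(N+1)\in(1,2)$ is the exponent conjugate to $2N/(N-1)$.

\begin{lemma}\label{Ltrace}
The measure $\mu$ vanishes on $\cH^{-\alpha}$-negligible sets and on sets of zero capacity. If $|h_k|\le Ce_k$ and $h_k\wto\lambda$, then $\chi h_k\wto\chi\lambda$ for every $\chi\in\W^{1,2}(\X)$.
\end{lemma}
\begin{proof}
For $\chi\in\W^{1,2}(\X)$, Theorem \ref{T4} gives
\begin{equation}\label{trace}
\int|\chi|\,e_k=\bar e_k\int|\chi|-\int\nabla|\chi|\cdot\nabla f_k\le C\big(\|\chi\|_\alpha+\|\nabla\chi\|_\alpha\big)\le C\|\chi\|_{\W^{1,2}} .
\end{equation}
When $\chi$ is Lipschitz, the same bounds hold for $\int|\chi|\,d\mu$. Hence $\mu$ vanishes on sets of zero capacity. Given finitely many balls $B_i$ of radii $r_i\le1$, take for $\chi$ the maximum of their standard cut-off functions. We obtain $\mu(\bigcup_iB_i)^\alpha\le C\sum_i\m(B_i)/r_i^\alpha$, so $\mu$ vanishes on $\cH^{-\alpha}$-negligible sets.

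The last assertion is clear for Lipschitz $\chi$. In general, take Lipschitz functions $\chi_j$ converging to $\chi$ in $\W^{1,2}(\X)$ and pointwise outside a set of zero capacity. By \eqref{trace}, they converge to $\chi$ in $\sL^1(\mu)$, and in $\sL^1(e_k\m)$ uniformly in $k$. Since $|\lambda|\le C\mu$, the assertion follows.
\end{proof}

\begin{lemma}\label{Lframes}
There is a countable family of frames such that the sets $\{\det G>0\}$ cover $\mu$-almost all of $\cR$.
\end{lemma}
\begin{proof}
The argument is the propagation of splitting used in \cite{BPS1}. Let $\delta>0$ be small. For each ball with rational radius $r$ and centre in a fixed countable dense set, choose a frame such that the average of $|G-I|+r^2|\nabla G|^2$ on the ball is at most $\delta$, if there is one. Let $Z$ be the set of points of $\cR$ at which every chosen $G$ is the limit of its averages and is singular. By Lemma \ref{Ltrace} it suffices to prove that $\cH^{-\alpha}(Z)=0$.

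By Proposition \ref{Psplit} and doubling, $Z=\bigcup_jZ_j$, where for $x\in Z_j$ and $r\le1/j$ one of the chosen frames satisfies $\fint_{B_{2r}(x)}(|G-I|+r^2|\nabla G|^2)\le C\delta$. Fix such $x$, $r$ and $G$. Suppose that $x'\in B_r(x)$ satisfies
\begin{equation}\label{good}
s^\alpha\fint_{B_s(x')}|\nabla G|^2\le\sqrt\delta\,r^{\alpha-2}\qquad\text{for all }s\le r .
\end{equation}
By the Poincar\'e inequality, the averages of $G$ on $B_s(x')$ and on $B_{s/2}(x')$ differ by at most $C\delta^{1/4}(s/r)^{1-\alpha/2}$. Summing over dyadic radii, the averages converge to a matrix within $C\delta^{1/4}$ of $I$. Hence $x'\notin Z$ if $\delta$ is small.

So \eqref{good} fails at every point of $Z_j\cap B_r(x)$. Vitali's lemma covers this set by balls $B_{5s_i}(x_i)$, centred in it, such that
\[
\sum_i\frac{\m(B_{5s_i}(x_i))}{(5s_i)^\alpha}\le\frac{Cr^{2-\alpha}}{\sqrt\delta}\int_{B_{2r}(x)}|\nabla G|^2\le C\sqrt\delta\;\frac{\m(B_r(x))}{r^\alpha}.
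\]
For small $\delta$ we have $C\sqrt\delta\le1/2$, and by doubling the same inequality forces $5s_i\le r/2$. Thus any cover of $Z_j$ by balls centred in $Z_j$, of radii at most $1/j$, can be replaced by another one for which the largest radius and the sum of the gauges are at most half as large. Starting from a finite cover and iterating, we get $\cH^{-\alpha}(Z_j)=0$.
\end{proof}

\subsection{Rectifiability and integrality}

For $g\in\cD$ set $v_{g,k}:=\nabla f_k\cdot\nabla g$ and $v_g:=\nabla f_\infty\cdot\nabla g$. By Proposition \ref{Pcalc},
\begin{equation}\label{gradv}
\nabla v_{g,k}=Q_k(\nabla g)+R_k,\qquad R_k:=(\Hess f_k-Q_k)(\nabla g)+\Hess g(\nabla f_k).
\end{equation}
By Theorem \ref{T4}, the first term of $R_k$ is bounded in $\sL^2$. The second is bounded by the product of a fixed $\sL^2$ function and a sequence bounded in $\sL^2$. Hence \emph{the functions $|R_k|$ are equi-integrable}, and their weak limits do not charge $S$. Moreover $v_{g,k}$ is bounded in $\BV(\X)$. So $v_{g,k}\to v_g$ in $\sL^1$, and $v_g\in\BV(\X)$.

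\begin{lemma}\label{LQ}
For all $g,h\in\cD$ we have $Q_k(\nabla g,\nabla h)\wto(\nabla h\cdot Dv_g)\mres S$.
\end{lemma}
\begin{proof}
Integrating by parts and using Theorem \ref{Tbv}, we get $\nabla v_{g,k}\cdot\nabla h\wto\nabla h\cdot Dv_g$. Any subsequential limit of $Q_k(\nabla g,\nabla h)$ is concentrated on $S$, while any subsequential limit of $R_k\cdot\nabla h$ vanishes on $S$. The claim follows from \eqref{gradv}.
\end{proof}

We now fix a frame $(g_1,\dots,g_n)$ and set $\Omega:=S\cap\{\det G>0\}$.

\begin{proposition}\label{Prect}
The set $\Omega$ is $(n-1)$-rectifiable. There are a unit vector field $\nu$ and a function $\vartheta>0$, defined $\cH$-a.e.\ on $\Omega$, such that for every $g$ in the linear span of the frame
\[
\mu\mres\Omega=\vartheta\,\cH\mres\Omega,\qquad Dv_g\mres\Omega=\vartheta\,(\nu\cdot\nabla g)\,\nu\,\cH\mres\Omega .
\]
\end{proposition}
\begin{proof}
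Let $J:=S\cap\bigcup_iJ_{v_{g_i}}$. Since $\cH(S)<\infty$, Theorem \ref{Tbv} provides a unit vector field $\nu$ and functions $\sigma_i$ on $J$ such that $Dv_{g_i}\mres S=\sigma_i\,\nu\,\cH\mres J$. Set $\nu_i:=\nu\cdot\nabla g_i$. By Lemma \ref{LQ},
\[
Q_k(\nabla g_i,\nabla g_j)\wto\sigma_i\nu_j\,\cH\mres J .
\]
The left-hand side is symmetric in $i$ and $j$, so $\sigma_i\nu_j=\sigma_j\nu_i$. By \eqref{adj}, $\sum G^*_{ij}\nu_i\nu_j=\det G$. Hence $(\nu_i)_i\ne0$ on $J\cap\Omega$, and there $\sigma_i=\vartheta\nu_i$ for a single function $\vartheta$.

Next, \eqref{adj} with $Y=Y'=\nabla u_k$ reads $\det G\,|Q_k|=\sum G^*_{ij}\,Q_k(\nabla g_i,\nabla g_j)$. The coefficients are Sobolev functions. By Lemma \ref{Ltrace} and \eqref{Qmu}, we obtain
\[
\det G\;\mu=\sum_{i,j}G^*_{ij}\,\sigma_i\nu_j\,\cH\mres J .
\]
On $\Omega$ this says that $\mu=\vartheta\,\cH\mres J$. Since $\cH\mres S\le C\mu$, it follows that $\cH(\Omega\setminus J)=0$ and that $\vartheta>0$. Thus $\Omega$ is rectifiable. The formula for $Dv_g$ follows by linearity.
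\end{proof}

\begin{proposition}\label{Pint}
The function $\vartheta/a$ takes integer values $\cH$-a.e.\ on $\Omega$.
\end{proposition}
\begin{proof}
Let $g$ belong to the span of the frame. In this proof $C$ does not depend on $g$, while $C_g$ may. Set
\[
w:=\frac34\int_{-1}^u(1-t^2)\,dt\in[0,1],\qquad s:=\nabla z\cdot\nabla g .
\]
Then $\nabla w=\frac{3y^2}{4\ep}\nabla z$, so \eqref{gradv} becomes $\nabla v_{g,k}=s\nabla w+R_k$. We also have $|s|\le C_g$ and $\min\{w,1-w\}\le Cy^2$. Consider the complex valued Sobolev functions
\[
Z_k:=\exp(2\pi i\,v_{g,k})\,\big(\cos2\pi w-i\,s\sin2\pi w\big).
\]
When $s=\pm1$, the second factor undoes the rotation of the first across a layer. It differs from $1$ by at most $C_gy^2$, so $Z_k\to Z:=\exp(2\pi i\,v_g)$ in $\sL^1$. A direct computation gives
\begin{equation}\label{gradZ}
\exp(-2\pi i\,v_{g,k})\nabla Z_k=2\pi(s^2-1)\sin(2\pi w)\nabla w-i\sin(2\pi w)\nabla s+2\pi i\big(\cos2\pi w-is\sin2\pi w\big)R_k .
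\end{equation}

The third term on the right is equi-integrable. The second tends to zero in $\sL^1$, because by Corollary \ref{Cequi}
\[
\int y^2|\nabla s|\le C_g\Big(\int y^2\Big)^{1/2}\Big(\int y^2|\Hess z|^2+\int|\Hess g|^2\Big)^{1/2}\le C_g\,\ep^{1/6}.
\]
Since $s^2\le q|\nabla g|^2$, the modulus of the first term is at most
\begin{align*}
\frac{Cy^2}\ep|s^2-1|&\le\frac{Cy^2}\ep\Big(q|\nabla g|^2-s^2+\big|a_k^2|\nabla g|^2-1\big|+|b|\,|\nabla g|^2\Big)\\
&\le C\Big(|Q_k|\,|\nabla g|^2-Q_k(\nabla g,\nabla g)\Big)+C\big|a_k^2|\nabla g|^2-1\big|\,e_k+C_g\frac{y^2|b|}\ep .
\end{align*}
We pass to the limit using \eqref{Qmu}, Lemmas \ref{Ltrace} and \ref{LQ}, Corollary \ref{Cequi} and the lower semicontinuity of the total variation. We then restrict to $\Omega$ and use Proposition \ref{Prect}. The result is
\[
\big(|D\operatorname{Re}Z|+|D\operatorname{Im}Z|\big)\mres\Omega\le C\Big(|\nabla g|^2-(\nu\cdot\nabla g)^2+\big|a^2|\nabla g|^2-1\big|\Big)\,\vartheta\,\cH\mres\Omega .
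\]
On $\Omega$ the jump of $v_g$ has size $\vartheta|\nu\cdot\nabla g|$. Write $g=\sum c_ig_i$ and $c\cdot\nu:=\sum c_i\nu_i$. By item 1 of Theorem \ref{Tbv}, we obtain $\cH$-a.e.\ on $\Omega$
\begin{equation}\label{quant}
\big|\exp(2\pi i\,\vartheta\,c\cdot\nu)-1\big|\le C\vartheta\Big(c^TGc-(c\cdot\nu)^2+\big|a^2\,c^TGc-1\big|\Big).
\end{equation}
At $\cH$-a.e.\ point of $\Omega$ this holds for all $c\in\mathbb Q^n$, and hence for all $c\in\R^n$. At such a point choose $c:=a^{-1}G^{-1}(\nu_i)_i$. By \eqref{adj}, $c\cdot\nu=a^{-1}$ and $c^TGc=a^{-2}$. The right-hand side of \eqref{quant} vanishes, so $\exp(2\pi i\,\vartheta/a)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Items 1 and 2 are contained in Proposition \ref{Psupp}. By Lemma \ref{Lframes}, countably many sets $\Omega$ cover $S\cap\cR$ up to a $\mu$-negligible set, which is also $\cH$-negligible by item 1. Thus item 3 follows from Propositions \ref{Prect} and \ref{Pint}. Item 4 follows from Lemma \ref{Ltrace} and item 1.
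\end{proof}

\begin{remark}\label{Rsmooth}
Lemma \ref{LQ} and Proposition \ref{Prect} identify the limit of $Q_k$ on $\cR$ as $\nu\otimes\nu\,\mu$. On an open set where $\X$ is a smooth weighted manifold, the stress-energy identity holds for all smooth compactly supported vector fields and passes to the limit. There, $\mu$ is a stationary integral varifold for the weighted area.
\end{remark}

\section{Existence of minimal hypersurfaces}\label{S5}

In this section $n\ge2$ and $\X$ has singular set of codimension two.

\subsection{Min-max values}

Let $\cB:=\{u\in\W^{1,2}(\X):|u|\le1\}$. The genus of a compact symmetric set $A\subset\cB$ is the least $j$ for which there is an odd continuous map $A\to\R^j\setminus\{0\}$, and is $+\infty$ if there is none. We recall three properties (see \cite{Str}). The sphere $\mathbb S^p$ has genus $p+1$. Taking the image under an odd continuous map does not decrease the genus. Intersecting with the zero set of an odd continuous real function decreases it by at most one. For $p\ge0$ we define
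\[
c_p(\ep,a):=\inf\Big\{\max_AE_{\ep,a}:A\subset\cB\text{ compact, symmetric, of genus at least }p+1\Big\},
\]
and $\ell_p(a):=\liminf_{\ep\to0}c_p(\ep,a)$. These numbers are non-decreasing in $p$, and
\begin{equation}\label{cont}
c_p(\ep,a')\le\max\big\{1,\sup(a'/a)^2\big\}\,c_p(\ep,a).
\end{equation}

The only deformation that we need is one step of the convex splitting scheme \cite{ES}.

\begin{lemma}\label{LT}
For $\ep\le1$ there is an odd map $T:\cB\to\cB$, continuous from $\sL^2$ to $\W^{1,2}$, whose image is precompact in $\W^{1,2}(\X)$ and whose fixed points are the solutions for $(\ep,a)$. It satisfies
\[
\Lip(Tu)\le C/\ep,\qquad E_{\ep,a}(Tu)\le E_{\ep,a}(u)-c\,\|Tu-u\|^2_{\W^{1,2}},
\]
where $C$ depends only on $\X$ and $\max a$, and $c=c(\ep,a)>0$.
\end{lemma}
\begin{proof}
Let $L:=4\max a^2$ and $\Phi(t):=\frac12Lt^2-\frac12a^2(1-t^2)^2$. On $[-1,1]$ the function $\Phi$ is convex and $|\Phi'|\le L$. Define $Tu$ as the solution $v$ of $-\ep^2\Delta v+Lv=\Phi'(u)$. Then $|v|\le1$ and $|\Delta v|\le2L/\ep^2$. This gives precompactness, and the Lipschitz bound follows from \eqref{lip} with $r=\ep$. Finally, set $\mathcal Q(v):=\frac12\int(\ep^2|\nabla v|^2+Lv^2)$, so that $\frac{4\ep}3E_{\ep,a}(v)=\mathcal Q(v)-\int\Phi(v)$. By the convexity of $\Phi$ and the equation for $v$,
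\[
\frac{4\ep}3\big(E_{\ep,a}(v)-E_{\ep,a}(u)\big)\le\mathcal Q(v)-\mathcal Q(u)-\int\Phi'(u)(v-u)=-\mathcal Q(v-u).\qedhere
\]
\end{proof}

The next lemma replaces the upper bound of Gromov and Guth \cite{Guth}. As in \cite{GG1}, we use the roots of polynomials to position the layers.

\begin{lemma}\label{Lupper}
For every weight $a$ and every $p$ we have $\limsup_{\ep\to0}c_p(\ep,a)<\infty$. Moreover $\ell_p(a)=o(p)$, and $\ell_p(a)\le Cp^{1/N}$ if $\X$ is non-collapsed.
\end{lemma}
\begin{proof}
Cover $\X$ by finitely many balls $B_i=B_{r_i}(x_i)$ with $r_i\le\diam(\X)/4$, and set $\delta_i:=\m(B_i)/r_i$. We claim that for small $\ep$
\begin{equation}\label{upper}
c_p(\ep,a)\le C\Big(\sum_i\delta_i+p\max_i\delta_i\Big),\qquad C=C(\X,a).
\end{equation}
Choose $x_i'$ with $\sd(x_i,x_i')=2r_i$. Let $i(x)$ be the first index such that $x\in B_i$, and define
\[
\chi(x):=\min\Big\{1,\ \ep^{-1}\min_i|\sd(x,x_i)-r_i|\Big\},\qquad h(x):=\sd(x,x'_{i(x)})+i(x)\big(\diam(\X)+2\big).
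\]
On $\{\chi>0\}$ the index $i(x)$ is locally constant, so $h$ is locally $1$-Lipschitz there. For a real polynomial $P\ne0$ of degree at most $p$, with set of complex roots $Z_P$, put
\[
\psi_P(t):=\operatorname{sgn}P(t)\,\min\{1,\ep^{-1}\operatorname{dist}(t,Z_P)\},\qquad u_P:=\chi\,\psi_P(h).
\]
The function $\psi_P$ is $\ep^{-1}$-Lipschitz, and hence $u_P$ is $2\ep^{-1}$-Lipschitz. The set $\{|u_P|<1\}$ is contained in the union of $\{\chi<1\}$ and of at most $p$ sets of the form $\{|h-t|<\ep\}$. On each of the latter, $i(x)$ is constant. By \eqref{annuli} and doubling,
\[
\m(\{|u_P|<1\})\le C\ep\Big(\sum_i\delta_i+p\max_i\delta_i\Big).
\]
The energy density of $u_P$ is at most $C/\ep$, and it vanishes almost everywhere outside this set. The map $P\mapsto u_P$ is odd, and it is continuous in $\sL^2$ by the continuity of the roots. So $\{Tu_P:P\in\mathbb S^p\}$ is admissible for $c_p(\ep,a)$, and \eqref{upper} follows.

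Every $x\in\X$ satisfies $\liminf_{r\to0}\m(B_r(x))/r=0$. For $x\in\cR$ this holds because $\m(B_{r/2}(x))/\m(B_r(x))\to2^{-n}\le1/4$. For $x\notin\cR$ it follows from $\cH^{-\alpha}(\{x\})=0$. By compactness there are covers with $\max_i\delta_i$ arbitrarily small, so \eqref{upper} gives $\ell_p(a)=o(p)$. In the non-collapsed case, a cover by $Cr^{-N}$ balls of radius $r$ gives $\ell_p(a)\le C(r^{-1}+pr^{N-1})$, and we take $r$ comparable to $p^{-1/N}$.
\end{proof}

By \eqref{cont} and Lemma \ref{Lupper}, each $\ell_p$ is finite and continuous on $\cA$.

We now perturb a weight $a$ inside a non-empty open set $U$. Fix $\zeta\in\cD$, non-negative, compactly supported in $U$ and equal to $1$ on a ball $U'$. For $s\ge0$ set
\begin{equation}\label{as}
a_s:=\sqrt{a^2+s\zeta},\qquad\Pi_\ep(u):=\frac3{8\ep}\int\zeta\,(1-u^2)^2,\qquad\text{so that}\quad E_{\ep,a_s}=E_{\ep,a}+s\,\Pi_\ep .
\end{equation}
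The curve $s\mapsto a_s$ is continuous in $\cD$.

\begin{lemma}\label{Lcrit}
Let $\ep,s\in(0,1]$ and $p\ge0$. There are $s'\in[0,s]$ and a solution $u$ for $(\ep,a_{s'})$ such that
\[
E_{\ep,a_{s'}}(u)=c_p(\ep,a_{s'}),\qquad\Pi_\ep(u)\ge\frac{c_p(\ep,a_s)-c_p(\ep,a)}s .
\]
Moreover, there is a solution for $(\ep,a)$ with energy $c_p(\ep,a)$.
\end{lemma}
\begin{proof}
Write $E_t:=E_{\ep,a_t}$ and $c(t):=c_p(\ep,a_t)$. Since $\Pi_\ep$ is non-negative and bounded on $\cB$, the function $c$ is non-decreasing and Lipschitz. Fix $s'\ge0$ and let $T$ be the map of Lemma \ref{LT} for $a_{s'}$. For $t>0$ choose an admissible set $A$ with $\max_AE_{s'}\le c(s')+t^2$. As $T(A)$ is admissible too, there is $u_t\in A$ such that
\[
c(s')\le c(s'+t)\le E_{s'}(Tu_t)+t\,\Pi_\ep(Tu_t)\le E_{s'}(u_t)+t\,\Pi_\ep(Tu_t)\le c(s')+t^2+t\,\Pi_\ep(Tu_t).
\]
Hence $E_{s'}(u_t)$ and $E_{s'}(Tu_t)$ both tend to $c(s')$ as $t\to0$, and $Tu_t-u_t\to0$ in $\W^{1,2}(\X)$. Along a sequence $t\to0$, the functions $Tu_t$ converge to a fixed point $u$ of $T$. It satisfies $E_{s'}(u)=c(s')$, and $c'(s')\le\Pi_\ep(u)$ if $c$ is differentiable at $s'$. For the first assertion, choose a point of differentiability $s'\in(0,s)$ with $c'(s')\ge(c(s)-c(0))/s$. For the second, take $s'=0$.
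\end{proof}

\begin{lemma}\label{Lgap}
There is $\eta>0$ such that $c_{p+1}(\ep,a_s)\ge c_p(\ep,a)+\eta s$ for all $p\ge0$ and $\ep,s\in(0,1]$.
\end{lemma}
\begin{proof}
Let $A$ have genus at least $p+2$, and let $T$ be the map of Lemma \ref{LT} for $a_s$. The set $\{u\in T(A):\int_{U'}u=0\}$ has genus at least $p+1$. So it contains a function $u$ with $E_{\ep,a}(u)\ge c_p(\ep,a)$, and
\[
\max_AE_{\ep,a_s}\ge E_{\ep,a_s}(u)\ge c_p(\ep,a)+s\,\Pi_\ep(u).
\]
It remains to show that $V:=U'\cap\{|u|\le1/2\}$ has measure at least $c\ep$, with $c>0$ independent of $p$, $\ep$, $s$ and $A$. We may assume that $\m(V)\le\m(U')/10$. Since $|u|\le1$ and $\int_{U'}u=0$, each of the sets $U'\cap\{\pm u>1/2\}$ then has measure at least $\m(U')/4$. We apply the Poincar\'e inequality on $U'$ to the truncation of $u$ at height $1/2$. As $\Lip(u)\le C/\ep$, it gives $c\le\int_V|\nabla u|\le C\m(V)/\ep$.
\end{proof}

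\begin{corollary}\label{Cwidth}
For every weight $a$ and every $p\ge1$ we have $\ell_p(a)>0$, and some $\mu\in\cL(a)$ has area $\ell_p(a)$. For every $s\in(0,1]$ there is $p\ge1$ such that $\ell_p(a_s)>\ell_p(a)$.
\end{corollary}
\begin{proof}
Lemma \ref{Lgap} gives $\ell_{p+1}(a_s)\ge\ell_p(a)+\eta s$. The case $p=0$, together with \eqref{cont}, shows that $\ell_1(a)>0$. The measure $\mu$ is a limit of the energy measures of the solutions given by the last assertion of Lemma \ref{Lcrit}. If $\ell_p(a_s)=\ell_p(a)$ for all $p\ge1$, then $\ell_p(a)\ge\eta sp$, contradicting Lemma \ref{Lupper}.
\end{proof}

\subsection{Counting minimal hypersurfaces}

Theorem \ref{T3} enters the counting through the following lemma.

\begin{lemma}\label{Llattice}
Suppose that the linear span of $\cM(a)$ has finite dimension $d$. Then the union of the supports of the elements of $\cM(a)$ is not dense. Moreover, for $\Lambda\ge1$, at most $C\Lambda^d$ elements have area less than or equal to $\Lambda$.
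\end{lemma}
\begin{proof}
Choose a basis of the span inside $\cM(a)$, and let $S_0$ be the union of its supports. By Theorem \ref{T3}, $S_0$ is closed, $\m(S_0)=0$ and $\cH(S_0)<\infty$. Every element of $\cM(a)$ is supported in $S_0$, which proves the first assertion.

By the same theorem, every element of $\cM(a)$ equals $\theta\,a\,\cH\mres S_0$ for an integer valued function $\theta$, and its area is the norm of $\theta$ in $\sL^1(a\cH\mres S_0)$. These functions span a $d$-dimensional space $V$. We claim that the subgroup of integer valued functions in $V$ is discrete. Otherwise it contains non-zero elements $\theta_j\to0$, and then $\cH(\{\theta_j\ne0\})\to0$. A subsequence of $\theta_j/\|\theta_j\|$ converges in $V$ to a function of norm one which vanishes almost everywhere, a contradiction. A discrete subgroup of $V$ has at most $C\Lambda^d$ points in the ball of radius $\Lambda$.
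\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Item 1.} We may assume that the span of $\cM(a)$ has finite dimension $d$. We claim that $\ell_p(a)<\ell_{p+1}(a)$ for all $p\ge1$.

Suppose that equality holds for some $p$, and choose $\ep_k\to0$ with $c_{p+1}(\ep_k,a)\to\ell_{p+1}(a)$. Then $\gamma_k:=c_{p+1}(\ep_k,a)-c_p(\ep_k,a)\to0$. Let $U$ be any non-empty open set, define $a_s$ by \eqref{as}, and put $s_k:=\sqrt{\gamma_k}+1/k$. By Lemma \ref{Lgap}, for large $k$,
\[
\frac{c_{p+1}(\ep_k,a_{s_k})-c_{p+1}(\ep_k,a)}{s_k}\ge\eta-\frac{\gamma_k}{s_k}\ge\frac\eta2 .
\]
Lemma \ref{Lcrit} gives $s_k'\to0$ and solutions $u_k$ for $(\ep_k,a_{s_k'})$, of bounded energy, with $\Pi_{\ep_k}(u_k)\ge\eta/2$. Since $\Pi_{\ep_k}(u_k)\le C\int\zeta e_k$, a subsequential limit $\mu\in\cL(a)$ satisfies $\mu(U)>0$. As $U$ is arbitrary, this contradicts Lemma \ref{Llattice}, and the claim is proved.

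By Corollary \ref{Cwidth}, at least $p$ elements of $\cM(a)$ have area at most $\ell_p(a)$. Hence $p\le C(1+\ell_p(a))^d$ for all $p$. Lemma \ref{Lupper} now gives $d\ge2$, and $d\ge N$ in the non-collapsed case.

\emph{Item 2.} Let $s>0$ be small. By Corollary \ref{Cwidth} there is $p$ with $\ell_p(a_s)>\ell_p(a)$. Choose $\ep_k\to0$ with $c_p(\ep_k,a)\to\ell_p(a)$. Lemma \ref{Lcrit} gives solutions $u_k$ for $(\ep_k,a_{s_k'})$, of bounded energy, with $\liminf_k\Pi_{\ep_k}(u_k)>0$. Along a subsequence $s_k'\to s'\in[0,s]$, and the energy measures converge to some $\mu\in\cL(a_{s'})$ with $\mu(U)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For a non-empty open set $U$ we define, following \cite{Li},
\[
\mathcal O_U:=\big\{a\in\cA:\text{ for some }p\ge1,\text{ every }\mu\in\cL(a)\text{ of area }\ell_p(a)\text{ satisfies }\mu(U)>0\big\}.
\]
This set is open. Indeed, fix $p$, let $a_j\to a$ in $\cA$, and suppose that $\mu_j\in\cL(a_j)$ has area $\ell_p(a_j)$ and $\mu_j(U)=0$. A subsequential weak limit $\mu$ has area $\ell_p(a)>0$ and satisfies $\mu(U)=0$. It belongs to $\cL(a)$ by a diagonal argument. So, for each $p$, the condition in the definition of $\mathcal O_U$ fails on a closed set.

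Let $\{U_j\}$ be a countable basis of non-empty open subsets of $\X$. The boundary of an open set is nowhere dense, so
\[
\mathcal G:=\cA\setminus\bigcup_j\partial\mathcal O_{U_j}
\]
is residual in the Baire space $\cA$. Let $a\in\mathcal G$, and suppose that the set $\mathcal C$ of the areas of the elements of $\cM(a)$ contains no open interval. We show that each $U=U_j$ is met by some $a$-minimal hypersurface.

Define $a_s$ by \eqref{as} and let $s_0\in(0,1]$. By Corollary \ref{Cwidth}, for some $p\ge1$ the continuous function $s\mapsto\ell_p(a_s)$ is not constant on $[0,s_0]$. Hence $\ell_p(a_s)\notin\mathcal C$ for some $s\le s_0$. Let $\mu\in\cL(a_s)$ have area $\ell_p(a_s)$. If $\mu(U)=0$, then $a_s=a$ near $\supp(\mu)$, so that $\mu\in\cM(a)$ and $\ell_p(a_s)\in\mathcal C$, which is false. Therefore $a_s\in\mathcal O_U$. Since $s_0$ is arbitrary, $a$ lies in the closure of $\mathcal O_U$. As $a\notin\partial\mathcal O_U$, we conclude that $a\in\mathcal O_U$. By Corollary \ref{Cwidth}, some $\mu\in\cL(a)$ then satisfies $\mu(U)>0$.

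This proves the dichotomy. If the span of $\cM(a)$ were finite dimensional, then by Lemma \ref{Llattice} the union of the supports would not be dense and $\mathcal C$ would be countable. So in both cases the span is infinite dimensional.
\end{proof}

\end{document}
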